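# Insulating Phases of Bosons at Unit Filling in a Strong Incommensurate 1D Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We treat the Bose-Hubbard chain in an Aubry-André potential rigorously, at unit filling and small hopping $J$, in any sector $U\ge\kappa\Delta$ with $\kappa>2/3$. We prove that the ground state is localized for every interaction strength and every lattice phase, with no resonant parameters excluded. The superfluid fraction is exponentially small in the system size, so superfluid resonances in this sector terminate. For most $U<2\Delta$ the insulator is a compressible Bose glass. This region is cut by infinitely many gapped stripes along the rays $U=2\Delta|\cos\pi n\beta|$. The proof rests on a density sum rule, which allows the four Fermi points to resonate only in pairs.

---

Cold atoms in optical lattices realize the superfluid to Mott-insulator transition [1] and give access to the Bose glass expected in a disordered potential [2]. A second, incommensurate lattice is a convenient substitute for disorder [3]. Without interactions it localizes the atoms once its strength $\Delta$ exceeds twice the tunneling energy $J$ [4].

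Bar-Gill, Pugatch, Rowen, Katz and Davidson [5] mapped the interacting model at unit filling, using eight-site diagonalization and mean field theory. They found superfluid, Mott and Bose-glass regions, and superfluid stripes which they attributed to many-body resonances. Later simulations refined this diagram and found gaps at incommensurate densities [6–8]. Roux et al. [7] noted that part of the unit-filling glass might have a gap too small to resolve. For spin-1/2 fermions, Gonçalves et al. [9] recently found gapped phases on some of the rays $U=2\Delta|\cos\pi n\beta|$, by perturbation theory and numerics.

The closest rigorous work is Mastropietro's [10]. He proved ground-state localization for weakly interacting spinless fermions with two Fermi points, which must be Diophantine or exactly resonant. A result that excludes parameters leaves room for thin superfluid stripes.

Here we exclude no parameters within the sector, and treat soft-core bosons with $U$ of order $\Delta$ and four Fermi points. Our induction follows one-body ideas of Sinai and of Fröhlich, Spencer and Wittwer [11,12]. The resolvent identity is replaced by a Simon-Lieb inequality [13]. Such inequalities were obtained by path switching for classical XY spins [14], and for dimers and quantum XY spins [15]. We derive the versions we need. The main new step is a sum rule that controls the many-body resonances at all scales.

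The Hamiltonian is

$$H=-J\sum_x(a_x^\dagger a_{x+1}+{\rm h.c.})+\Delta\sum_x\cos2\pi(\theta+x\beta)\,n_x+\frac U2\sum_x n_x(n_x-1),\tag{1}$$

with $\beta$ the golden ratio. We call $\theta+x\beta$ mod 1 the *phase* of site $x$. The only arithmetic input is $\|n\beta\|\ge c/|n|$, where $\|\cdot\|$ is the distance to the integers. It implies that, of $d$ consecutive sites, an arc of length $r$ holds the phases of $dr+O(\log d)$, and of at most $C(1+dr)$.

Consider $N=L$ particles on the ring $x=1,\dots,L$. Let $E(\vartheta)$ be the ground-state energy with phase twist $\vartheta$, so that $f_s=L[E(\vartheta)-E(0)]/J\vartheta^2$, and let $\rho_{xy}=\langle a_x^\dagger a_y\rangle$.

The limit $\omega(\mu)=\lim L^{-1}\inf{\rm spec}(H-\mu N)$ is concave, and independent of $\theta$ and of boundary conditions. Let $M$ be the interval of $\mu$ at which it has a supporting line of slope $-1$. The length of $M$ is the charge gap at unit filling. We call the system *compressible* if $M=\{\mu\}$ and $2\omega(\mu)-\omega(\mu+h)-\omega(\mu-h)\ge ch^2$ for all small $h$.

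**Theorem.** *Fix $\kappa\in(2/3,2)$. There are $c,j_0>0$ such that the following hold for $U\ge\kappa\Delta$ and $0<J\le j_0U$.*

*(i) For every $\theta$, every $\vartheta$ and all large $L$,*
$$0\le E(\vartheta)-E(0)\le U(J/U)^{cL}.$$
*Moreover, $\rho_{xy}\le(J/U)^{cd}$ whenever $x$ is at distance at least $d\ge(\log L)^{240}$ from $y$ and from at most five exceptional sites. The largest eigenvalue of $\rho$ is $O((\log L)^{240})$.*

*(ii) The system is compressible for all $U/\Delta\in[\kappa,2]$ outside a set whose measure tends to zero with $J/\Delta$.*

*(iii) Let $n\ge1$ and $u_n=2|\cos\pi n\beta|>\kappa$. There is $c_n>0$ such that, for $J/\Delta\le c_n$, the charge gap is at least $c_n\Delta(J/\Delta)^n$ on an interval of $U/\Delta$ of length $c_n(J/\Delta)^n$, centered at $u_n+O(J^2/\Delta^2)$.*

We use units $\Delta=1$, or $U=3$ if $U>3\Delta$. Until the end of the proof we assume $U\le2+2J^{1/4}$. For an interval or ring $\Lambda$, let $K_\Lambda=H_\Lambda-\mu N$, with lowest eigenvalue $\Omega_\Lambda$. Its *gap* is the distance to the next eigenvalue in Fock space.

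Hopping changes $\Omega_\Lambda$ by $O(J|\Lambda|)$. Comparing with $J=0$ and using concavity, unit filling forces $\mu=U/2+o(1)$ as $J\to0$. Since $\kappa>2/3$, a third particle on a site then always costs a fixed positive energy.

We need three elementary estimates. First, $N$, $\sum n_x^2$ and the hopping operator are bounded by $C(K_\Lambda-\Omega_\Lambda+|\Lambda|)$. Hence low eigenvalues have Lipschitz constant $C|\Lambda|$ in all parameters, and ${\rm Tr}\,e^{-(K_\Lambda-\Omega_\Lambda)}\le e^{C|\Lambda|}$.

Next, at inverse temperature $T\ge1$ put $Z_\Lambda(\phi)={\rm Tr}\,e^{-TK_\Lambda+i\phi N}$, $Z_\Lambda=Z_\Lambda(0)$, and

$$G_\Lambda(x,y;\tau)=Z_\Lambda^{-1}{\rm Tr}\,e^{-(T-\tau)K_\Lambda}a_xe^{-\tau K_\Lambda}a_y^\dagger,\qquad \chi_\Lambda=\int_0^TG_\Lambda\,d\tau .$$

The energy-entropy inequality [16] gives $T\langle a_x^\dagger[K,a_x]\rangle\ge\langle n_x\rangle\log\frac{\langle n_x\rangle}{\langle n_x\rangle+1}\ge-1$. At the site of largest density $\bar n$ this implies $U\bar n^2\le C\bar n+1$. So densities are bounded, also in every ground state. Cauchy-Schwarz and convexity in $\tau$ then give $0\le G_\Lambda\le C$.

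Finally, the spectral representation gives

$$\chi_B\le C/g\quad\text{if $K_B$ has gap}\ge g,\ \ |B|\le g^{-1/2},\ \ T\ge g^{-2}.\tag{2}$$

We now derive the correlation inequalities. Replace each site by $m$ spins $1/2$, with $a_x=S_x^-/\sqrt m$, with $n_x$ the number of up spins, and with interaction $\frac U2(mn_x-S_x^+S_x^-)$. For total spin $m/2-j$ this interaction equals $\frac U2n_x(n_x-1)+\frac U2j(m+1-j)$. The conserved sectors with $j>0$ have multiplicity at most $m^j$, so they drop out as $m\to\infty$, and we recover (1). It thus suffices to treat hard-core bosons, whose world lines have positive weights.

Superpose two world-line configurations, and mark the space-time points of their common region at which the occupations disagree. A hop ends one marked segment on each of its two spins, so segments and hops join into disjoint loops and paths. A path ends at an inserted operator or at a time boundary. A hop leaving the common region is regarded as two inserted operators, one on either side.

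To *switch* a path, exchange the occupations along it, and hand each of its hops and end operators to the other configuration. This yields a valid pair. It preserves the product of the weights, the total particle number and the set of paths.

Apply this first with open time boundaries. Let $E_N\le E_N'$ be the two lowest energies with $N$ particles.

- A pair with $N+1$ and $N-1$ particles has a path from time $0$ to $T$ whose switching gives an $(N,N)$ pair.
- In a $2\times2$ minor of the $N$-particle matrix $e^{-TH}$, pairs without a path from $0$ to $T$ cancel, by switching all paths that end at $T$. The remaining pairs switch to $(N\pm1,N\mp1)$ pairs.

The multiplicities of these maps are bounded independently of $T$. Letting $T\to\infty$,

$$2E_N\le E_{N+1}+E_{N-1}\le E_N+E_N'.\tag{3}$$

Thus every $N$ minimizes $K_\Lambda$ for some $\mu$. Also, *the gap of $K_\Lambda$ is the distance from $\mu$ to the nearest addition energy $E_N-E_{N-1}$.*

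Now take periodic time and $x\in B\subset\Lambda$. Pair a configuration for $G_\Lambda(x,y)$ with one for $Z_B$, and switch the path starting at $a_x$. This map is injective, so

$$G_\Lambda(x,y;\tau)\le 1_{y\in B}\,G_B(x,y;\tau)+J\sum_{(b,b')}\int_0^TG_B(x,b;\tau-\tau')\,G_\Lambda(b',y;\tau')\,d\tau',\tag{4}$$

where the sum runs over bonds with $b\in B$ and $b'\in\Lambda\setminus B$.

Call $B=[b_1,b_2]$ *$\eta$-opaque* if $G_\Lambda(y,y';\tau)\le\eta$ for all intervals $\Lambda\supseteq B$, all $y\le b_1$, $y'\ge b_2$ and all $\tau$. If two intervals $X,Y$ overlap in such a $B$, and $T^2\eta$ is small, then

$$|Z_{X\cup Y}(\phi)Z_B(\phi)-Z_X(\phi)Z_Y(\phi)|\le CT^2\eta\,Z_XZ_Y .\tag{5}$$

Indeed, if no path crosses $B$, switching all paths that end on its right side maps pairs on $(X\cup Y,B)$ bijectively to pairs on $(X,Y)$. If a path crosses, switch that one. Each configuration is then left with two inserted operators, on opposite sides of $B$. So in either ensemble a crossing has probability at most $CT^2\eta$.

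The same estimate applies to a ring paired with $B$. Without a crossing, the paths match each hop into $B$ with a hop out of $B$ on the same side. Hence the winding number $W$ satisfies

$$P(W\ne0)\le CT^2\eta.\tag{6}$$

The multiscale construction uses

$$\lambda_0=(\log1/J)^{1/3},\quad\lambda_{k+1}=\lambda_k^{20},\quad\ell_k=\lambda_k^3,\quad r_k=e^{-\lambda_k^{3/2}},\quad\varepsilon_k=e^{-\lambda_k^2},$$

with $R_0=1$ and $R_k=\ell_k^2$ for $k\ge1$. Stage $k$ has four labelled *Fermi phases* $\pm z_1,\pm z_2$, each either *live* or *dead*. They define an occupation function

$$\nu_k(\varphi)=\sum_{i=1,2}\big(1+\lfloor\varphi-z_i\rfloor-\lfloor\varphi+z_i\rfloor\big),\qquad\int_0^1\nu_k=2-2z_1-2z_2.\tag{7}$$

The spectrum near a Fermi phase is described by a *core* of parameter $\delta$. This is an interval $B$, of length polynomial in $\log(1/\delta)$, together with a center $\theta_c$. On $I=\{|\theta-\theta_c|\le\delta^{100}\}$, the operator $K_B(\theta)$ has a group of low eigenvalues lying at least $\delta^{17}$ below the rest. At $\theta_c$ the group has width at most $\delta^{500}$.

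The group is of one of two forms. A *plain* group has at most three eigenvalues, with consecutive particle numbers. A *mixed* group has eigenvalues $e_0$, $e_-\le e_+$, $e_2$, with particle numbers $N,N+1,N+1,N+2$. The addition energies within the group, minus $\mu$, are its *levels* $F$. If there are two we write $F_-\le F_+$. In the mixed case

$$F_-=f_1-\sqrt D,\qquad F_+=f_2+\sqrt D,$$
$$f_1=\tfrac12(e_++e_-)-e_0,\qquad f_2=e_2-\tfrac12(e_++e_-),\qquad D=\tfrac14(e_+-e_-)^2 .$$

Plain levels, $f_i$ and $D$ are analytic and bounded within distance $\delta^{18}$ of $I$. Their second derivatives are therefore at most $\delta^{-37}$.

A core is also either *monotone*, or *symmetric* with spectrum even in $s=\theta-\theta_c$. On $I$ we require:

| | plain | mixed |
|---|---|---|
| monotone | $\lvert F'\rvert\ge\delta^5$ | $\lvert f_i'\rvert\ge\delta^5$ and $(f_i^2-D)''\ge\delta^5$ |
| symmetric | $\lvert F''\rvert\ge\delta^5$, with $F_-''<0<F_+''$ if there are two levels | $D''\ge\delta^5$ |

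With $\sigma=\delta^6$, these conditions imply

$$|F(\theta)|\ge\sigma|\theta-\alpha|\quad\text{(monotone, with $\alpha$ the zero of $F$)},\tag{8}$$
$$|F(s)-F(s')|\ge\sigma|s^2-s'^2|\quad\text{(symmetric)}.\tag{9}$$

In (9), $F_-$ decreases and $F_+$ increases with $|s|$.

The plain cases are immediate. In the monotone mixed case, the convex function $f_i^2-D$ is nonpositive at the zero of $f_i$, so it has a root on either side. One factor $f_i\pm\sqrt D$ vanishes at each root. Dividing $f_i^2-D$ by the unwanted factor, which has Lipschitz constant $C|B|$, gives (8). In the symmetric mixed case, $dD/d(s^2)\ge\delta^5/2$ and $\sqrt D\le\delta^{99}$. So $d\sqrt D/d(s^2)$ far exceeds $|df_i/d(s^2)|\le\delta^{-37}$, which gives (9).

In a symmetric core at most one level changes sign. We call $\theta_c\pm s_0$ the two zeros of the core, where $\pm s_0$ are the sign changes, and $s_0=0$ if there are none. In every core the zeros lie within $\delta^{200}$ of $\theta_c$. By (3), (8) and (9),

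$$\text{gap of }K_B(\theta)\ge\sigma\,{\rm dist}(\theta,\text{zeros})^2\quad\text{on }I.\tag{10}$$

At stage 0 single sites play the role of cores. The levels $\cos2\pi\theta-\mu$ and $\cos2\pi\theta+U-\mu$ are symmetric about $0$ and $1/2$. They obey (9) for $|s|\le0.3$, and (10) holds for all $\theta$, with a constant $\sigma$. Their zeros, in the above sense, are $\pm z_1$ and $\pm z_2$, with $0\le z_1<1/4<z_2\le1/2$. All four are live.

The step from $k$ to $k+1$ will choose a number $\delta_k$, with $\log(1/\delta_k)$ between $\lambda_k$ and $C\lambda_k$. It will attach a core of parameter $\delta_k$ to each live Fermi phase of stage $k$. Put $p_k=\delta_k^{100}$. A site is *$k$-resonant* if its phase is within $p_k/2$ of such a Fermi phase, and its *$(k+1)$-box* is the corresponding translate of the core. These boxes will have length at most $110\ell_{k+1}$. They will be equal or disjoint, and will contain no $k$-resonant site closer than $\ell_{k+1}$ to their ends.

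An interval is *$k$-admissible* if, for all $j<k$, it contains the box of each of its $j$-resonant sites. A site is *$k$-clear* if, for all $j<k$, no site within $200\ell_{j+1}$ of it has phase within $2p_j$ of a live Fermi phase of stage $j$. Cutting at clear sites preserves admissibility, even if $\theta$ is then changed by $e^{-\lambda_k}$.

Any $10^4\ell_k$ consecutive sites include a $k$-clear one. To see this, descend through the scales. At scale $j$ at most four sites are offending, and removing their neighborhoods leaves an interval longer than $10^4\ell_j$.

We prove three statements at each stage.

**(A$_k$)** Let $\Lambda$ be $k$-admissible with $|\Lambda|\le\ell_{k+1}^2$. Suppose its phases are at distance at least $r\in[r_k,e^{-\lambda_k}]$ from the live Fermi phases. Then its gap is at least $r^7$, and its ground state has $\sum_{x\in\Lambda}\nu_k(\theta+x\beta)$ particles.

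**(B$_k$)** Let $T\ge r_k^{-14}$ and $\Gamma(x)=\sup_\tau G_\Lambda(x,y;\tau)$. Suppose $[x-R_k,x+R_k]\subset\Lambda$ contains neither $y$ nor a site with phase within $r_k$ of a live Fermi phase. Then
$$\Gamma(x)\le J^{1/2}\max_{|x'-x|\le R_k}\Gamma(x').$$
This persists if $U$ and $\mu$ are changed by at most $r_k^8$.

**(C$_k$)** Suppose $\mu\in M$, or $N=L$ minimizes $K$ on a ring with $L\ge e^{20\lambda_k}$. Then
$$|z_1+z_2-\tfrac12|\le e^{-\lambda_k/2}.\tag{11}$$

Statement (A$_0$) follows by treating the hopping as a perturbation of size $CJ|\Lambda|$. Statement (B$_0$) follows from (2) and (4) with $B=\{x\}$.

Let $k\ge1$, and suppose the $k$-boxes have been built. Their construction will ensure that the particle number formula of (A$_k$) holds on each box, away from its zeros. It will also move the Fermi phases by much less than $p_{k-1}$.

Call an interval *ordinary* if it is $(k-1)$-admissible, has no $(k-1)$-resonant site, and has length at most $\ell_k^2$. By (A$_{k-1}$) its gap is at least $(p_{k-1}/2)^7$, and $\nu_k=\nu_{k-1}$ on it. If its length is at least $\ell_k/2$, it is $e^{-\lambda_k^{5/2}}$-opaque for $e^{\lambda_k}\le T\le e^{\lambda_k^{9/4}}$. Indeed, apply (4) to the part of $\Lambda$ left of its midpoint, at a cost $CT$. Then iterate (B$_{k-1}$) from the midpoint $\ell_k/5R_{k-1}\ge\lambda_k^{2.7}/5$ times.

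Any $k$-admissible interval has a *standard cover* by its $k$-boxes and by ordinary intervals, cut at $(k-1)$-clear sites. Consecutive pieces overlap in ordinary intervals of length at least $\ell_k/2$.

Spectra can be glued across such overlaps. Consider a cover of an interval of length at most $\ell_{k+1}^2$, and let $r_k^3\le g\le e^{-\lambda_k}$. Suppose all overlaps and pieces have gap at least $g$, apart from at most two pieces. Suppose each of these has a low group of width at most $g^5$, lying at least $g$ below the rest.

Form a *model spectrum* by adding one low eigenvalue from each piece and subtracting the ground-state energies of the overlaps. Treat particle numbers likewise. Assume the model has at most four values, and at most two for each particle number. We claim:

$$\begin{gathered}\text{the true low spectrum equals the model within }\varepsilon_k\text{, sector by sector,}\\ \text{and all other eigenvalues lie at least }g^2\text{ higher.}\end{gathered}\tag{12}$$

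To prove this, shift the model minimum to zero. Iterate (5) and take Fourier coefficients in $\phi$. For $g^{-2}\le T\le2g^{-4}$, the true and model traces of $e^{-TK}$ then agree within $e^{-\lambda_k^{2.4}}$, both in total and in each sector.

Let $x_i=e^{-e_i/g^2}$ for the true eigenvalues $e_i$. The first three power sums of the $x_i$ all equal the number of model values, up to $O(g^3)$. Therefore $\sum x_i(1-x_i)^2=O(g^3)$. So exactly that many $x_i$ are near 1, and the others sum to $O(g^3)$. This gives the separation. At $T=g^{-4}$ and $2g^{-4}$ the higher states are negligible, and two power sums fix the at most two low eigenvalues of a sector to within $\varepsilon_k$. This proves (12).

Statement (A$_k$) is (12) for the standard cover with $g=r^3$, using (10).

For (B$_k$), apply (4) to an interval $B\ni x$ with $k$-clear ends within $10^4\ell_k$ of $x$. By (A$_k$) and (2) this costs $Cr_k^{-7}$. From either end we may then iterate (B$_{k-1}$) at least $\lambda_k^{2.7}$ times, which more than compensates. Only gaps of size at least $r_k^7$ were used, so the bound survives the stated changes of $U$ and $\mu$.

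For the sum rule (C$_k$), open the ring and trim it to $k$-clear ends, at an energy cost $O(\ell_k)$. Apply (5) to the standard cover at $T=\varepsilon_k^{-2}$ and take logarithms. For chemical potentials within $r_{k-1}^8$ of $\mu$ this gives

$$\Omega_\Lambda=\sum_{\rm pieces}\Omega_X-\sum_{\rm overlaps}\Omega_B+O(L\varepsilon_k+\ell_k).\tag{13}$$

For $k=0$ the same holds with single sites as pieces, by dropping the hopping.

Put $r=e^{-\lambda_k}$. A piece or overlap whose phases stay at distance $r$ from the live Fermi phases has gap at least $r^3$. Its energy is linear on $[\mu-r^3,\mu+r^3]$, with slope $-\sum\nu_k$. The other pieces contain a fraction $O(\ell_k^2r)$ of the sites, and have slopes $O(|X|)$. On the other hand, unit filling gives $\Omega(\mu\pm r^3)\le\Omega(\mu)\mp r^3L$. Comparing the two and using (7),

$$|2-2z_1-2z_2-1|\le C\ell_k^2r+Cr^{-3}\Big(\varepsilon_k+\frac{\ell_k+\log L}{L}\Big).$$

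This proves (11). For $\mu\in M$, let $L\to\infty$ in (13) and argue in the same way with $\omega$.

We now carry out the step $k\to k+1$, assuming (11). Write $\ell=\ell_{k+1}$, and list the following numbers:

- $\min_{|n|\le10^4\ell}\|z+n\beta-z'\|$, for live Fermi phases $z,z'$ with different labels;
- the excitation energies within the low groups of the existing cores, at their centers and zeros.

There are fewer than 50 of them. So for some $\delta=\delta_k=e^{-1000^j\lambda_k}$ with $0\le j<50$, each is either at least $\delta$ or at most $\delta^{1000}$. Call $z,z'$ *linked* if their minimum is at most $\delta^{1000}$, and *paired* if in addition it is attained at $|n|\le100\ell$.

Since $\|\frac12-n\beta\|\ge c/(1+|n|)$, the sum rule (11) forbids a link between $z_1$ and $-z_2$. It also forbids links from $z_1$ to both $z_2$ and $-z_1$, because these would again place $z_1+z_2$ near a multiple of $\beta$. The other labels are treated in the same way. Hence *each Fermi phase is linked to at most one other.* This is where unit filling closes the induction.

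First we reduce the existing cores. A core with two zeros within $\delta^{1000}$ of each other is *whole*. All other zeros are *simple*. Choose a reference point $\theta_*$: the center for a whole symmetric core, and otherwise a zero. Retain the eigenvalues whose excitation energy at $\theta_*$ is at most $\delta^{1000}$. The others have excitation energy at least $\delta$. By (3) the retained particle numbers are consecutive, and $e_+$ is retained only if all four eigenvalues are.

- At a simple zero, any second level exceeds $\delta^3$ in modulus, by (8) and (9). So exactly one level is retained, and its slope is at least $\sigma\delta\ge\delta^2$ in modulus. By the particle number formula, the slope is negative at $z_i$ and positive at $-z_i$.
- A whole core that retains four eigenvalues keeps its conditions from the table.
- Any other whole core becomes plain. Then (8) or (9) gives $|F'|\ge\sigma/2$ or $|F''|\ge\sigma$ at $\theta_*$, with the required signs.

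A whole monotone core retains both levels. A whole symmetric core may retain none. In that case $s_0=0$, and we declare its two Fermi phases dead from stage $k+1$ on. They never move again.

The retained data are analytic within distance $\delta^2$ of $\theta_*$, so their first three derivatives are at most $\delta^{-7}$ near $\theta_*$. The bounds just listed therefore hold, up to a factor 2, on $|\theta-\theta_*|\le\delta^{90}$.

Next we build the new cores. Put site 0 at phase near $z$, and site $n$ at phase near $z'$ if $z$ is paired with $z'$. Extend by between $\ell$ and $2\ell$ on each side, to $k$-clear ends, and call the result $B'$. Make mirror-image choices for $-z$.

If $z'=-z$, choose $B'$ symmetric under $x\to n-x$. Let $\theta_c$ be the solution of $2\theta_c+n\beta\in\mathbb Z$ nearest to $z$. The spectrum is then even about $\theta_c$. In all other cases put $\theta_c=z$.

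For $|\theta-\theta_*|\le\delta^{90}$, all sites of $B'$ other than $0$ and $n$ stay at phase distance $\delta/2$ from the live Fermi phases. The new boxes also have the promised geometry. Two $k$-resonant sites within $10^4\ell$ of each other belong to linked Fermi phases. Either they are paired and share a box, or they are more than $100\ell$ apart and have boxes of radius at most $2\ell$.

Cover $B'$ by the old boxes of sites $0$ and $n$, and by $k$-admissible intervals that overlap these boxes in ordinary intervals of length at least $\ell_k/2$. By (A$_k$), we may apply (12) with $g=\delta^8$. For $k=0$ the same conclusion follows by dropping the hopping.

For a whole core or an unpaired simple zero, the model is the retained group. For two paired simple zeros with levels $F_a,F_b$, the model is mixed, with

$$f_1=f_2=\tfrac12(F_a+F_b),\qquad D=\tfrac14(F_a-F_b)^2,\qquad f_i^2-D=F_aF_b .$$

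If $z'=-z$ the slopes are opposite, and $D''\ge\delta^4/4$. Otherwise they have the same sign, so $|f_i'|\ge\delta^2/2$ and $(F_aF_b)''\ge\delta^4/4$.

The true and model functions differ by $O(\varepsilon_k)$, and both are analytic and bounded within distance $\delta^{18}$. Finite differences with step $\varepsilon_k^{1/3}$ show that their first two derivatives differ by at most $\varepsilon_k^{1/4}$. Hence $B'$ is a core of parameter $\delta$.

Its zeros, read as phases of the sites $0$ and $n$, are the new Fermi phases. They have moved by $O(\delta^{200})$. It remains to check the particle number formula on $B'$.

At both ends of $I$ it holds by (A$_k$). Inside $I$, a dead Fermi phase contributes no net jump to the formula. The reason is that admissibility places the partner site in $B'$ too, and the two jumps cancel exactly. For a monotone core, the values at the ends of $I$ force a unit jump of the correct sign at each zero. For a symmetric core, the particle number differs by $\pm1$ on $|s|<s_0$, and we choose the sign in $z=\theta_c\pm s_0$ to reproduce this. The induction is complete.

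We can now prove part (i). By (3), choose $\mu$ so that $N=L$ minimizes $K$ on the ring. The construction runs up to the first stage $k_*$ with $L<e^{20\lambda_{k_*}}$. Then $R_{k_*}^2\le(\log L)^{240}$ and $r_{k_*}\ll1/L$. So at most four sites have phase within $r_{k_*}$ of a live Fermi phase. These sites, and site 1 where the ring closes, are the exceptional ones.

Start at $x$, apply (B$_k$) with the least possible $k$, move to the maximizing site, and repeat. This can continue until we come within $R_{k_*}+1$ of $y$ or of an exceptional site. A step with $k\ge1$ occurs only within $R_{k-1}$ of a site whose phase is within $r_{k-1}$ of a Fermi phase of stage $k-1$. Among $d\ge R_{k_*}^2$ consecutive bonds, such steps can cross at most

$$\sum_{k=1}^{k_*}CR_k(1+dr_{k-1})\le d/4$$

bonds. Every other bond needs a step of its own. So there are at least $d/2$ steps, and

$$G(x,y;\tau)\le CJ^{d/4}.\tag{14}$$

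As $T\to\infty$, the Gibbs state becomes an equal mixture of at most $CL$ ground states, each with $\rho_{xy}\ge0$. Hence $\rho_{xy}\le CLJ^{d/4}\le J^{d/5}$ for $N=L$. Take $d=(\log L)^{240}$. Up to negligible entries, $\rho$ is a band matrix of width $d$ plus a block of size $O(d)$, both with bounded entries. Its norm is therefore $O(d)$.

One of the arcs between exceptional sites has length at least $L/5-1$. By (4) and (14) it is $CTJ^{L/44}$-opaque. Take $T=J^{-L/200}$. By (6), a twist changes the $N=L$ trace by at most

$$CT^3J^{L/44}e^{CL}e^{-T\Omega}\le\tfrac12e^{-T\Omega}.$$

The twisted trace is thus at least $\frac12e^{-T\Omega}$. It is also at most $e^{CL-T[E(\vartheta)-\mu L]}$. Hence $E(\vartheta)-E(0)\le CL/T$. The lower bound $E(\vartheta)\ge E(0)$ is the Perron-Frobenius inequality.

For part (ii), fix an arbitrarily small $\eta>0$ and take $U\le2-\eta$, so that both stage 0 levels change sign. Let $\mu$ be the midpoint of $M$. The construction then runs forever.

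As long as no link has occurred, each $z_i$ is the zero of a single level $F_i$. At that zero, $|\partial_\theta F_i|<7$ and $|\partial_UF_i-(i-1)|<0.1$. Indeed, both bounds hold with a margin at stage 0. Since (12) persists when $U$ changes by $\delta_k^{90}$, each step alters these derivatives by less than $\delta_k$.

Suppose the first link occurs at stage $k$. By (11), $z_1$ is within $Ce^{-\lambda_k/2}$ of some $\zeta=n\beta/2+j/4$ with $|n|\le10^4\ell_{k+1}$, and $z_2$ is equally close to $\frac12-\zeta$. The function

$$\Phi(U)=F_2(\tfrac12-\zeta)-F_1(\zeta)$$

does not depend on $\mu$. At the given $U$ it satisfies $|\Phi|\le e^{-\lambda_k/3}$. By analyticity, $\Phi'\ge1/2$ within distance $e^{-\lambda_k/10}$ of that $U$.

Each such function thus confines $U$ to a set of measure $Ce^{\lambda_k/10-\lambda_k/3}$. The function is determined by $\zeta$, two boxes and two particle numbers, so there are at most $\lambda_k^C$ choices. Summing over $k$, the set of $U$ for which a link ever occurs has measure tending to zero with $J$.

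Now suppose no link ever occurs. Every small $h$ lies in one of the ranges $[\varepsilon_k^{1/3},r_{k-1}^8]$. Form $2\Omega(\mu)-\Omega(\mu+h)-\Omega(\mu-h)$ from (13). The overlaps contribute zero, since their gaps exceed $h$. Each piece contributes a nonnegative amount, by concavity. A box whose resonant site has phase within $h/20$ of $z_1$ has $|F_1|\le h/2$, and contributes at least $h/2$. Such sites have density $h/10$. Therefore

$$2\omega(\mu)-\omega(\mu+h)-\omega(\mu-h)\ge h^2/20-C\varepsilon_k\ge h^2/25 .$$

Since $\mu$ is its midpoint, $M$ is a single point. This proves (ii).

Part (iii) needs only one scale. At $J=0$, $U=u_n$, $\mu=u_n/2$ we have $2z_i\equiv\pm n\beta$, so each Fermi phase is exactly paired with its mirror image. Mark the sites whose phases are within a small $n$-dependent distance of a Fermi phase. They come in pairs $\{x,x+n\}$, and different pairs are more than $100n$ apart. All other sites have single-site gaps bounded below.

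The box $B=[x-n,x+2n]$ has a symmetric mixed group. Its functions $f_1,f_2,D$ are analytic in $s,U,\mu$ and in the individual hopping amplitudes. As in (9), $F_-$ decreases and $F_+$ increases with $|s|$. At $s=0$,

$$F_+-F_-=(f_2-f_1)+2\sqrt D .$$

The difference $f_2-f_1=e_0+e_2-e_+-e_-$ vanishes when any of the $n$ bonds between the two sites is cut. It is also even in each amplitude, by a gauge transformation. So it is $O(J^{2n})$.

By reflection symmetry, $\sqrt D$ is the modulus of the off-diagonal element of the effective $2\times2$ Hamiltonian. This first appears at order $J^n$. All intermediate states lie higher in energy, so all contributions at that order have the same sign. Hence $F_+-F_-\ge cJ^n$.

For the two families of pairs, the midpoints $(F_++F_-)/2$ at $s=0$ are $u_n/2-\mu+O(J^2)$ and $U-u_n/2-\mu+O(J^2)$. The implicit function theorem gives a curve $U(J),\mu(J)$ on which both vanish. Within distance $c_nJ^n$ of this curve, every such box has gap at least $cJ^n$.

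Let $\Lambda$ contain the boxes of all its marked sites. Integrate (4) over $\tau$, using these boxes at marked sites and $B=\{x\}$ elsewhere. A box step costs $CJ^{1-n}$. It is followed by at least $n+1$ single-site steps, each of which gains $CJ$. Thus

$$\max\chi_\Lambda\le CJ^{-n}+\tfrac12\max\chi_\Lambda,$$

and $\chi_\Lambda$ stays bounded as $T\to\infty$.

If $\mu$ were an addition energy, two positive ground states with consecutive particle numbers would give $\chi_\Lambda\ge cT$. So the particle number is constant throughout this connected parameter region. Letting $J\to0$ at generic $\theta$ identifies it with the atomic count, whose density is exactly 1. This proves (iii).

The same argument covers the remaining range $U>2+2J^{1/4}$. With $\mu=1+J^{1/4}$, every isolated site has one particle and gap at least $J^{1/4}$. Single-site steps keep $\chi$ bounded as the hopping is turned on, so $N=L$ on the ring. They also give (14), and (i) follows as before. ∎

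The two kinds of pairs have different physical effects. Pairs of equal slope occur near $U=2\Delta|\sin\pi n\beta|$, where two singly occupied sites at the Fermi level resonate with an empty and a doubly occupied one. Resonances between configurations are the mechanism to which Ref. [5] attributes its stripes, and part (i) shows that they cannot sustain superflow at small hopping.

Mirror pairs open gaps, on the rays identified for fermions in Ref. [9]. For fermions, spin exchange suppresses some of these gaps. For bosons every ray in our sector carries one. The widest stripe has $n=1$, with hybridization amplitudes $J$ and $2J$ for the two families. To first order in $J$ it covers $|U-u_1\Delta|<3J$, with $u_1\approx0.725$, which makes it the natural experimental target.

In conclusion, the superfluid region of the unit-filling phase diagram is bounded in each sector $U\ge\kappa\Delta$ with $\kappa>2/3$. Beyond it, the region $U<2\Delta$ is mostly a compressible Bose glass, interrupted by gapped stripes in a dense set of directions. The threshold $j_0$ given by the proof is far too small for comparison with experiment, and we have not proved that the superfluid exists at larger hopping. The range $U\le2\Delta/3$ also remains open. A third pair of Fermi points appears there, and the sum rule no longer restricts resonances to pairs.

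---

[1] M. Greiner et al., Nature **415**, 39 (2002).

[2] M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[3] L. Fallani et al., Phys. Rev. Lett. **98**, 130404 (2007); C. D'Errico et al., Phys. Rev. Lett. **113**, 095301 (2014).

[4] S. Aubry and G. André, Ann. Israel Phys. Soc. **3**, 133 (1980).

[5] N. Bar-Gill, R. Pugatch, E. Rowen, N. Katz and N. Davidson, arXiv:cond-mat/0603513.

[6] T. Roscilde, Phys. Rev. A **77**, 063605 (2008).

[7] G. Roux, T. Barthel, I. P. McCulloch, C. Kollath, U. Schollwöck and T. Giamarchi, Phys. Rev. A **78**, 023628 (2008).

[8] H. Yao, T. Giamarchi and L. Sanchez-Palencia, Phys. Rev. Lett. **125**, 060401 (2020).

[9] M. Gonçalves, P. Kattel, M. Abreu, D. A. Huse, T. Giamarchi, S. Gopalakrishnan and J. H. Pixley, arXiv:2612.11901.

[10] V. Mastropietro, Phys. Rev. Lett. **115**, 180401 (2015); Commun. Math. Phys. **342**, 217 (2016); **351**, 283 (2017).

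[11] Ya. G. Sinai, J. Stat. Phys. **46**, 861 (1987); J. Fröhlich, T. Spencer and P. Wittwer, Commun. Math. Phys. **132**, 5 (1990).

[12] Y. Forman and T. VandenBoom, arXiv:2107.05461; H. Cao, Y. Shi and Z. Zhang, arXiv:2310.07407.

[13] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, Commun. Math. Phys. **77**, 127 (1980).

[14] D. van Engelenburg and M. Lis, arXiv:2110.09465.

[15] *Geometric Correlation Inequalities for the Quantum XY and Dimer models*, arXiv:2612.37706.

[16] O. Bratteli and D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2* (Springer, 1997), Sec. 5.3.1.
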